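\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathcal E}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qed}{\hfill$\square$\medskip}

\begin{document}

\title{Self-dual functionals with zero infimum: Generic resolutions for the three-dimensional Euler and weakly dissipative Navier--Stokes evolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
For the equations of incompressible flow, Ghoussoub's self-dual functional has infimum zero exactly when the data can be approximated, in the energy space, by the data of smooth solutions. We prove this density on the three-dimensional torus, on any time interval, for the Euler equations and for the Navier--Stokes equations with any viscosity and dissipation $(-\Delta)^\alpha$, $0<\alpha\le\alpha_0$. Here $\alpha_0$ is a small absolute constant. Consequently these equations are globally well posed for a dense $G_\delta$ set of initial velocities and forces: there is exactly one weak solution obeying the energy inequality, and it satisfies the energy equality. For generic data, the Leray--Hopf solutions of the classical Navier--Stokes equations converge strongly as the viscosity vanishes, with no anomalous dissipation. The proof replaces a Reynolds stress by a fast jet which draws its energy from the surrounding flow. The case $\alpha=1$ at fixed viscosity is not reached.

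\tableofcontents

\section{Introduction}

In \cite{G1}, building on \cite{BE,G2}, Ghoussoub proposed to solve evolutions $\dot u+\Lambda u+\partial\Phi(u)\ni f$, $u(0)=u_0$, with $\Phi$ convex and $\langle\Lambda u,u\rangle=0$, by minimizing
\begin{equation}\label{I}
\begin{split}
I(u)={}&\int_0^T\big\{\Phi(u)+\Phi^*(f-\dot u-\Lambda u)-\langle f,u\rangle\big\}\,dt\\
&+\tfrac12\|u(0)\|^2-2\langle u_0,u(0)\rangle+\|u_0\|^2+\tfrac12\|u(T)\|^2 .
\end{split}
\end{equation}
This functional is non-negative and vanishes only on solutions, so the method depends on showing that its infimum is zero. The argument of \cite[Section 5]{G1} needs $\Lambda$ to map the path space into $L^2(0,T;V^*)$, where $V$ is the energy space. For fluids, the energy bounds provide this in dimension two but not in dimension three. The sequel \cite{GM} obtains Leray solutions in dimension three by a regularization.

We study the value of the infimum for the following problem on $[0,T]\times\T^3$:
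\begin{equation}\label{NS}
\left\{\begin{array}{rcl}
\partial_tu+(u\cdot\nabla)u+\nu(-\Delta)^\alpha u+\nabla p&=&f\\
\dv u&=&0\\
u(0)&=&u_0 .
\end{array}\right.
\end{equation}
The Euler equations are the case $\nu=\alpha=0$. Let $H$ be the space of divergence-free $L^2$ fields of mean zero, and let $V=H\cap H^\alpha$. The data $(u_0,f)$ lie in
\[
\mathcal X=H\times L^2(0,T;V^*).
\]
With $\Lambda u=\PP\dv(u\otimes u)$, $A=(-\Delta)^\alpha$, $\nu>0$ and $\Phi(u)=\frac\nu2\langle Au,u\rangle$, completing the square gives, for smooth $u$,
\begin{equation}\label{square}
I(u)=\frac1{2\nu}\int_0^T\|\dot u+\Lambda u+\nu Au-f\|_{V^*}^2\,dt+\|u(0)-u_0\|^2 .
\end{equation}
The question is therefore whether every singularity can be avoided by an arbitrarily small change of the data in $\mathcal X$.

We find an absolute constant $\alpha_0>0$ such that the following hold for every $T>0$, both for the Euler equations and when $\nu>0$ and $0<\alpha\le\alpha_0$.
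\begin{itemize}
\item The data for which (\ref{NS}) has a smooth solution on $[0,T]$ are dense in $\mathcal X$. When $\nu>0$, this says that $\inf I=0$ for all data (Theorem \ref{dense} and Corollary \ref{inf}).
\item For a dense $G_\delta$ set of data in $\mathcal X$, there is exactly one weak solution satisfying the energy inequality. It is strongly continuous, satisfies the energy equality, and is stable under perturbations of the data and under vanishing viscosity (Theorem \ref{generic}).
\end{itemize}

For the classical Navier--Stokes equations, Fursikov \cite{F} proved that the forces admitting a strong solution are dense in $L^q(0,T;V^*)$ for $q<4/3$; see also Sohr and von Wahl \cite{SvW}. Such topologies are too weak to control the energy, and they do not yield generic uniqueness of Leray--Hopf solutions. Galeati \cite{Ga} proved that the unforced two-dimensional Euler equations are well posed for generic $L^2$ data. His proof relies on the global regularity of planar flows, and our Section 5 follows his Baire category argument.

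In dimension three, smooth solutions can blow up: see \cite{ABC} for the Euler equations and \cite{CMZ} for (\ref{NS}) with small $\alpha$ and a force. Admissible weak solutions of the unforced Euler equations exist for all data \cite{X}, but they are non-unique for a dense set of data \cite{SW}. Leray--Hopf solutions are also non-unique for small $\alpha$ \cite{CDD}, again for a dense set of data \cite{Go}. Our results show that, when the force is allowed to vary, data with more than one admissible solution form a meagre set.

The difficulty is that a small force cannot remove the energy which travels towards a singularity. In our construction the flow hands this energy to a small, very fast jet, made of thin layers and running along a circular arc. The jet pushes on the ambient fluid, and its energy changes by the work that it does. By moving the circle, we make it exert any prescribed stress whose $L^1$ norm is small compared with the energy of the jet. We use this stress as an eddy viscosity. The jet starts with almost no energy, and a Lyapunov inequality shows that it is always charged before it is needed.

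Several ingredients come from earlier work. Layered flows and the Euler--Reynolds system are basic tools of convex integration \cite{DLS}. Bru\`e, Colombo and Kumar \cite{BCK} cancel a stress by sweeping it with a single moving vortex, and the time-sharing in Section 3 is the chattering of control theory. Surplus energy is stored in a concentrated Mikado flow \cite{DS,MS}. Shnirelman \cite{Sh} steered planar parallel flows with forces small in $L^2$. In contrast with convex integration, the error left by our construction is a force that is small in $L^2$, rather than the divergence of a small stress.

In Section 2 we turn two-phase flows into smooth ones. In Section 3 we prove the principle for removing Reynolds stresses. It is applied in Section 4 to the self-dual functional, and Section 5 contains the consequences for generic data.

\section{Basic properties of moderate flows and laminates}

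We write $\T=\R/2\pi\Z$. The $L^2$ norm is $\|\cdot\|$, the Leray projector is $\PP$, and $\|u\|_s=\|(-\Delta)^{s/2}u\|$. A \emph{flow} is a smooth field $v(t,x)$ on a compact time interval with $v(t)\in H$. For a smooth symmetric matrix field $R$, set
\[
\E(v,R)=\partial_tv+\PP\dv(v\otimes v+R),\qquad \E(v)=\E(v,0)=\dot v+\Lambda v .
\]
All our objects depend on a small parameter $\theta>0$, which we omit from the notation. Assertions about them are made for all sufficiently small $\theta$.

\begin{definition}\rm
A family $g$ of smooth functions is \emph{moderate} if there are numbers $C_0,C_1,\dots$, called its \emph{exponents}, such that for each $j$ we have $\|g\|_{C^j}\le\theta^{-C_j}$ when $\theta$ is small enough. The norm includes time derivatives.
\end{definition}

Only the exponents are tracked. How small $\theta$ must be may depend on everything else. Whenever a statement produces a moderate family, its exponents depend only on those in the hypotheses and on the accuracy $\beta$ requested.

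In the proofs, auxiliary small parameters are introduced one after another. For such a parameter $\eps$, the symbol $O(\eps^a)$ denotes a quantity bounded by $\theta^{-C}\eps^a$, where $C$ depends only on the exponents of the objects chosen \emph{before} $\eps$. Each parameter is then fixed comparable to a high power of $\theta$. This makes the errors $O(\eps^a)$, $a>0$, smaller than any given power of $\theta$, and it keeps all families moderate. The letter $C$ in front of an expression denotes an absolute constant.

The following lemma concerns a mixture with mean velocity $v$, in which a volume fraction $\chi$ moves with velocity $U$ along the level surfaces of a function $\phi$.

\begin{lemma}\label{lam}
Let $v$ be a flow on $[0,T]$. Let $\phi$, $U$ and $\chi=\chi_0^4\le\frac14$ be smooth on a relatively open set $\mathcal O\subset[0,T]\times\T^3$, with $\chi_0$ compactly supported in $\mathcal O$. Assume that $v,\phi,U,\chi_0$ and $|\nabla\phi|^{-1}$ are moderate, and that
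\begin{equation}\label{kin}
(\partial_t+v\cdot\nabla)\phi=(\partial_t+U\cdot\nabla)\phi=0,\qquad \partial_t\chi+\dv(\chi U)=0 .
\end{equation}
Put
\[
W=\frac{U-v}{1-\chi},\qquad \check v=v-\chi W,\qquad S=\chi(1-\chi)W\otimes W,
\]
\[
J=(\partial_t+U\cdot\nabla)U-(\partial_t+\check v\cdot\nabla)\check v,
\]
and let $J^\top$ be the component of $J$ orthogonal to $\nabla\phi$. Then for every $\beta>0$ there is a moderate flow $u$ such that, at every time,
\[
\|u-v\|^2\le\int\chi|W|^2dx+\theta^\beta,\qquad
\|\E(u)-\E(v,S)\|^2\le\int\chi|J^\top|^2dx+\theta^\beta .
\]
\end{lemma}

\noindent{\bf Proof:} \emph{The field.} Let $0<\eta<\frac18$. Choose a smooth nondecreasing $\kappa$ on $\R$ with $\kappa(z+1)=\kappa(z)+1$, with $\kappa=0$ on $[-1+\eta,-\eta]$, and with $|\kappa^{(j)}|\le C_j\eta^{-j}$. Thus $\kappa=1$ on $[\eta,1-\eta]$. Define functions of $(t,x,z)$ by
\[
h=\kappa(z)-\kappa(z-\chi),\qquad\Theta=h-\chi,\qquad\Xi=\int_0^\chi\big(\kappa(z-y)-z\big)\,dy .
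\]
They are $1$-periodic in $z$, they vanish where $\chi=0$, and $\partial_z\Xi=\Theta$. Since $0\le h\le1$ and $\int_0^1h\,dz=\chi$, we have $\int_0^1\Theta^2dz\le\chi$.

Let $N=\nabla\phi/|\nabla\phi|^2$. For a further small parameter $d$, define the moderate flow
\[
u=v+d\,\curl\big[\Xi(t,x,\phi/d)\,W\times N\big].
\]
By (\ref{kin}), $W\cdot\nabla\phi=0$, so that $\nabla\phi\times(W\times N)=W$. Hence, at $z=\phi/d$,
\[
u=v+\Theta W+d\,u_1,\qquad u_1=\curl_x(\Xi\,W\times N),\qquad\Omega:=u_1\cdot\nabla\phi=-\dv_x(\Xi W).
\]
It follows that $(\partial_t+u\cdot\nabla)\phi=d\,\Omega$, and therefore
\begin{equation}\label{two}
\partial_tu+u\cdot\nabla u=\mathcal D(v+\Theta W)\big|_{z=\phi/d}+O(d),
\end{equation}
where $\mathcal D=\partial_t+(v+\Theta W)\cdot\nabla_x+\Omega\,\partial_z$.

\emph{Away from the interfaces.} We have $\chi U+(1-\chi)\check v=v$. So the fraction $1-\chi$ satisfies the continuity equation with velocity $\check v$, and
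\[
B:=\partial_tv+\dv(v\otimes v+S)=\chi(\partial_t+U\cdot\nabla)U+(1-\chi)(\partial_t+\check v\cdot\nabla)\check v .
\]
If $z$ is at distance more than $\eta$ from $0$ and from $\chi$ modulo $1$, then $h$ is locally equal to $1$ or to $0$. Accordingly, $v+\Theta W$ is locally equal to $U$ or to $\check v$. In both cases
\begin{equation}\label{off}
\mathcal D(v+\Theta W)=B+\Theta J .
\end{equation}

\emph{At the interfaces.} We claim that $\mathcal Dh=O(\eta^{-1/4})$. We have
\[
\mathcal Dh=\kappa'(z)\,\Omega+\kappa'(z-\chi)\,\Omega_1,\qquad\Omega_1=(\partial_t+v\cdot\nabla)\chi+\Theta W\cdot\nabla\chi-\Omega,
\]
\[
\Omega=-\Xi\dv W-\big(\kappa(z-\chi)-z\big)W\cdot\nabla\chi .
\]
Since $\chi=\chi_0^4$, we have $\nabla\chi=O(\eta^{3/4})$ wherever $\chi\le2\eta$.

If $|z|\le\eta$, then $\Xi=O(\eta)$, and $\kappa(z-\chi)=0$ unless $\chi\le2\eta$. Thus $\Omega=O(\eta^{3/4})$. If $|z-\chi|\le\eta$, then $\Xi=\chi(1-\chi)+O(\eta)$, and
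\begin{align*}
\Omega_1&=(\partial_t+v\cdot\nabla)\chi+\big(\kappa(z)-\chi-z\big)W\cdot\nabla\chi+\Xi\dv W\\
&=\big[(\partial_t+v\cdot\nabla)\chi+\dv\big(\chi(1-\chi)W\big)\big]+\big(\kappa(z)-1\big)W\cdot\nabla\chi+O(\eta).
\end{align*}
The bracket vanishes by (\ref{kin}), and $\kappa(z)=1$ unless $\chi\le2\eta$. Thus $\Omega_1=O(\eta^{3/4})$, and the claim follows.

\emph{Conclusion.} Let
\[
F=\mathcal D(v+\Theta W)-B-\Theta\,(J\cdot N)\nabla\phi .
\]
This function is smooth and vanishes outside the support of $\chi$. By (\ref{off}) it equals $\Theta J^\top$, except on a set of $z\in[0,1]$ of measure at most $4\eta$, where it is $O(\eta^{-1/4})$. Hence
\[
\int_0^1|F|^2dz\le\chi|J^\top|^2+O(\eta^{1/2}).
\]
At $z=\phi/d$, the last term in $F$ differs by $O(d)$ from the gradient of $d\,\Xi\,J\cdot N$. So (\ref{two}) gives
\[
\|\E(u)-\E(v,S)\|\le\|F(t,\cdot,\phi/d)\|+O(d).
\]
Finally, let $g(x,z)$ be one of the functions $|F|^2$ and $\Theta^2|W|^2$ at a fixed time. Write $g-\int_0^1g\,dz=\partial_zg_1$ with $g_1$ periodic and compactly supported in $x$. At $z=\phi/d$ we have $\partial_zg_1=d\,N\cdot\nabla[g_1(x,\phi/d)]+O(d)$. An integration by parts gives
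\[
\int g(x,\phi/d)\,dx=\iint g\,dz\,dx+O(d).
\]
Both estimates follow by fixing first $\eta$ and then $d$.\qed

\section{A principle for removing Reynolds stresses}

In the following theorem, $k$ is a reserve of energy which pays for the work done by the stress $R$.

\begin{theorem}\label{remove}
There is an absolute constant $c_0>0$ with the following property. Let a flow $v$, a symmetric matrix field $R$ and a function $k(t)>0$ be given on $[0,T+1]$. Assume that $v,R,k$ and $1/k$ are moderate, and that
\begin{equation}\label{budget}
\|R(t)\|_{L^1}\le c_0k(t),\qquad\dot k(t)=-\int R:\nabla v\,dx .
\end{equation}
Then for every $\beta>0$ there is a moderate flow $u$ on $[0,T]$ such that, at every time,
\[
\|u-v\|\le2\sqrt k,\qquad\|\E(u)-\E(v,R)\|\le\theta^\beta .
\]
\end{theorem}

We first treat a stress carried by one moving ring. Let $\mathcal B=(1,2)\times(-1,1)\times(1,2)$. Fix $\mu=\mu_0^4$, with $0\le\mu_0\in C_c^\infty(\mathcal B)$ and $\int a_3^2\,\mu(a)\,da=2$. For $0<r\le\frac12$, $c\in\R^3$ and $Q\in SO(3)$, set
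\[
\Gamma(\psi,b,\rho)=c+rQ(\rho\cos\psi,\rho\sin\psi,b),\qquad n=Qe_3,\qquad\Pi=\mathrm{Id}-n\otimes n .
\]
Points are read modulo $2\pi\Z^3$. Let $e$ be the unit vector along $\partial_\psi\Gamma$. Define a smooth matrix field on $\T^3$ by
\[
\mathcal P_{c,Q}\big(\Gamma(\psi,b,\rho)\big)=\frac{\rho}{2\pi r^3}\Big(\int\mu(a_1,b,\rho)\,da_1\Big)\,e\otimes e,
\]
extended by zero. It is supported within distance $3r$ of $c$, and
\begin{equation}\label{ring}
\int\mathcal P_{c,Q}\,dx=\Pi,\qquad\int|\mathcal P_{c,Q}|\,dx=2 .
\end{equation}

\begin{lemma}\label{jet}
Let a flow $v$, a function $k(t)>0$ and a path $(c(t),Q(t))$ be given on $[0,T+1]$. Assume that $v,k,1/k,c,Q$ and $1/r$ are moderate, and put
\[
\delta=\sup_t\Big(\big|\dot k/k+\Pi(t):\nabla v(t,c(t))\big|+r\|\nabla^2v(t)\|_{L^\infty}\Big).
\]
Then for every $\beta>0$ there is a moderate flow $u$ on $[0,T]$ such that, at every time,
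\[
\|u-v\|\le\sqrt{2k}+\theta^\beta,\qquad\|\E(u)-\E(v,k\mathcal P_{c,Q})\|\le C\sqrt k\,\delta+\theta^\beta .
\]
\end{lemma}

\noindent{\bf Proof:} Now $\Gamma$ also depends on $t$. Let $m=\sqrt k/r$. For a small parameter $\eps$, define the fast angle $s(t)=\eps^{-1}\int_0^tm$.

We treat $s$ as an independent variable, so that the time derivative becomes $\partial_t+\eps^{-1}m\,\partial_s$. A prime denotes $\partial_s$, and $\langle\cdot\rangle$ denotes the mean over $s\in\T$. Call a function \emph{regular} if it is $2\pi$-periodic in $s$, smooth in all its variables including $\eps$ down to $\eps=0$, and each of its derivatives is $O(1)$. Taylor expansions in $\eps$ of regular functions can be differentiated in the other variables.

\emph{Step 1: the mean velocity.} Extend $\mu$ periodically in $a_1$, and define
\[
S_0\big(t,s,\Gamma(t,\psi,b,\rho)\big)=k\,r^{-3}\rho\,\mu(\psi-s,b,\rho)\,e\otimes e ,
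\]
extended by zero. Then $\langle S_0\rangle=k\mathcal P_{c,Q}$. The field
\[
v^\eps=v-\frac\eps m\,\PP\dv\int_0^s\big(S_0-\langle S_0\rangle\big)\,ds
\]
is regular. At $s=s(t)$ it is a flow, and
\begin{equation}\label{veps}
v^\eps=v+O(\eps),\qquad\E(v^\eps,S_0)=\E(v,k\mathcal P_{c,Q})+O(\eps).
\end{equation}

\emph{Step 2: material surfaces.} For $t\le T$ and $s(t)\le\psi\le s(t)+3$, let $\tau=s^{-1}(\psi)$. Then $t\le\tau\le t+O(\eps)$. Let $\mathcal R(t,\psi,b,\rho)$ be the position at time $t$ of the particle of $v^\eps$ which is at $\Gamma(\tau,\psi,b,\rho)$ at time $\tau$. By construction,
\begin{equation}\label{material}
\partial_t\mathcal R=v^\eps(t,\mathcal R)\qquad\text{for fixed }(\psi,b,\rho).
\end{equation}

Write $\psi=s+y$. Then $\mathcal R$ is found by solving
\[
\frac{d\tau}{dy_1}=\frac{\eps}{m(\tau)},\qquad\frac{dx}{dy_1}=\frac{\eps}{m(\tau)}\,v^\eps(\tau,s+y_1,x)\qquad(0\le y_1\le y),
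\]
with $\tau(0)=t$ and $x(y)=\Gamma(\tau(y),s+y,b,\rho)$, and taking $\mathcal R=x(0)$. These equations make sense for every $s$, and their Lipschitz constants are $O(\eps)$. Hence $\mathcal R$ is a regular function of $(t,s,y,b,\rho,\eps)$, and
\[
\mathcal R=\Gamma-\frac{\eps y}{m}\,\omega+O(\eps^2),\qquad\omega=v(t,\Gamma)-\partial_t\Gamma,
\]
where $\Gamma=\Gamma(t,s+y,b,\rho)$.

For $a\in\mathcal B$, define the path of the jet particle with label $a$ by
\[
X(t,a)=\mathcal R\big(t,\ s+a_1+\eps\zeta_1,\ a_2+\eps\zeta_2,\ a_3\big).
\]
The regular functions $\zeta_j(t,s,a)$, independent of $\eps$, will be chosen in Step 3. From now on $\Gamma$ and $\omega$ are evaluated at $(\psi,b,\rho)=(s+a_1,a_2,a_3)$, and $\Gamma_b=\partial_b\Gamma=rn$. Then
\[
X=\Gamma+\eps Y+O(\eps^2),\qquad Y=Y_0+\zeta_1\Gamma'+\zeta_2\Gamma_b,\qquad Y_0=-a_1\omega/m .
\]
For small $\eps$, the map $X(t,\cdot)$ is an embedding of $\mathcal B$ with regular inverse. On its image, define $U$, $\phi$ and $\chi$ by
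\[
U\circ X=\dot X,\qquad\phi\circ X=a_3,\qquad\chi\circ X=\frac{\eps^2\mu}{|\det\partial_aX|}.
\]
The two equations in (\ref{kin}) which involve $U$ hold by definition. By (\ref{material}), $\dot X-v^\eps(t,X)$ is a combination of $\partial_\psi\mathcal R$ and $\partial_b\mathcal R$. These vectors span the same plane as $\partial_{a_1}X$ and $\partial_{a_2}X$, which is the tangent plane to the level surface of $\phi$. So (\ref{kin}) holds exactly, with $v^\eps$ in place of $v$.

The functions $\eps^{-2}\chi$ and $\eps U$ are regular. At $\eps=0$ we have $\eps\dot X=m\Gamma'$ and $|\det\partial_aX|=r^3a_3$. In the notation of Lemma \ref{lam}, it follows that
\begin{equation}\label{S}
S=S_0+O(\eps)\ \text{ in }C^1_x,\qquad\int\chi|W|^2dx=2k+O(\eps).
\end{equation}
Moreover $\check v=v+\eps\cdot(\text{a regular field})$, so its acceleration is $O(1)$. Hence $J\circ X=\ddot X+O(1)$.

\emph{Step 3: the tangential acceleration.} We have
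\[
\ddot X=\eps^{-2}m^2\Gamma''+\eps^{-1}\big(m^2Y''+\dot m\Gamma'+2m\,\partial_t\Gamma'\big)+O(1).
\]
The vectors $\partial_{a_1}\Gamma=\Gamma'$, $\partial_{a_2}\Gamma=\Gamma_b$ and $\Gamma''$ are mutually orthogonal. So, for $j=1,2$,
\[
\ddot X\cdot\partial_{a_j}X=\eps^{-1}E_j+O(1),
\]
\[
E_j=\big(m^2Y''+\dot m\Gamma'+2m\,\partial_t\Gamma'\big)\cdot\partial_{a_j}\Gamma+m^2\,\Gamma''\cdot\partial_{a_j}Y .
\]
Let $E_j^0$ be this expression with $Y_0$ in place of $Y$. Using $\Gamma'''=-\Gamma'$ and $|\Gamma''|=|\Gamma'|=r\rho$, we find
\[
E_j=E_j^0+m^2|\partial_{a_j}\Gamma|^2\,\zeta_j'' .
\]
The coefficient of $\zeta_j''$ does not depend on $s$. We choose the periodic function $\zeta_j$, of mean zero, for which $E_j=\langle E_j^0\rangle$. It remains to compute these means.

For $j=1$ we have $\partial_{a_1}Y_0=Y_0'-\omega/m$. Also $\langle Y_0''\cdot\Gamma'+\Gamma''\cdot Y_0'\rangle=0$ and $\Gamma'\cdot\partial_t\Gamma'=0$. Integrating by parts in $s$, we obtain
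\[
\langle E_1^0\rangle=\dot m\,r^2\rho^2-m\langle\Gamma''\cdot\omega\rangle=\dot m\,r^2\rho^2+m\big\langle\Gamma'\otimes\Gamma':\nabla v(t,\Gamma)\big\rangle .
\]
Now $\langle\Gamma'\otimes\Gamma'\rangle=\frac12r^2\rho^2\Pi$, $\dot m/m=\dot k/(2k)$ and $|\Gamma-c|\le3r$. Therefore $|\langle E_1^0\rangle|\le Cmr^2\delta$.

For $j=2$, the vector $\Gamma_b$ does not depend on $s$, so the first product in $E_2^0$ has mean zero. Thus
\[
\langle E_2^0\rangle=-a_1m\,\big\langle\Gamma''\cdot\big((\Gamma_b\cdot\nabla)v(t,\Gamma)-\partial_t\Gamma_b\big)\big\rangle .
\]
Since $\langle\Gamma''\rangle=0$, this vanishes when $\nabla v(t,\Gamma)$ is replaced by $\nabla v(t,c)$. Therefore $|\langle E_2^0\rangle|\le Cmr^2\delta$ as well.

\emph{Step 4: conclusion.} The vectors $\partial_{a_1}X$ and $\partial_{a_2}X$ are within $O(\eps)$ of orthogonal vectors with lengths in $[r,2r]$. Step 3 and $mr=\sqrt k$ give
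\[
|J^\top|\le C\eps^{-1}\sqrt k\,\delta+O(1).
\]
Since $\int\chi\,dx=\eps^2\int\mu\,da$, it follows that
\[
\Big(\int\chi|J^\top|^2dx\Big)^{1/2}\le C\sqrt k\,\delta+O(\eps).
\]
Fix $\eps$ and apply Lemma \ref{lam} to $(v^\eps,\phi,U,\chi)$. Together with (\ref{veps}) and (\ref{S}), it gives both estimates.\qed

\noindent{\bf Proof of Theorem \ref{remove}:} We move the ring so that its stress equals $R$ on average, up to a pressure.

\emph{Step 1: a distribution of rings.} For $\vartheta\in\T^2$, let $Q(\vartheta)$ be the rotation by $\vartheta_2$ about $e_2$ followed by the rotation by $\vartheta_1$ about $e_3$. Then $n(\vartheta)$ covers the unit sphere. Give $\T^2$ its normalized measure. The function $p_0=1-\frac23\cos2\vartheta_2$ satisfies
\[
p_0\ge\tfrac13,\qquad\int p_0\,d\vartheta=1,\qquad\int p_0\Pi\,d\vartheta=\tfrac23\,\mathrm{Id}.
\]
The matrices $\Pi(\vartheta)$ span the space of symmetric matrices. So there is a linear map $M\mapsto L_M\in C^\infty(\T^2)$ on that space with $\int L_M\Pi\,d\vartheta=M$ and $|L_M|\le C'|M|$, where $C'$ is absolute.

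For $z=(c,\vartheta)\in\T^5$, put
\[
p(t,z)=\Big(3C'\big(|R(t,c)/k|^2+c_0^2\big)^{1/2}+\gamma(t)\Big)p_0(\vartheta)+L_{R(t,c)/k}(\vartheta),
\]
where $\gamma(t)$ is determined by $\int p\,dz=1$. By (\ref{budget}), if $c_0$ is a small absolute constant, then $\gamma\ge\frac12(2\pi)^{-3}$. Thus $p$ is moderate and $p\ge\gamma/3$. For a scalar function $q$ we have
\begin{equation}\label{mean}
k\int p(t,c,\vartheta)\,\Pi(\vartheta)\,d\vartheta=R(t,c)+q(t,c)\,\mathrm{Id}.
\end{equation}
Write $\mathcal P_z=\mathcal P_{c,Q(\vartheta)}$. From (\ref{ring}) and the size of the support of $\mathcal P_z$,
\begin{equation}\label{conv}
k\int\mathcal P_z(x)\,p(t,z)\,dz=R+q\,\mathrm{Id}+O(r)\quad\text{in }C^1_x .
\end{equation}

\emph{Step 2: a path with this distribution.} After $r$, choose a large integer $K$, and let
\[
Z(\tau)=(\tau,K\tau,K^2\tau,K^3\tau,K^4\tau)\in\T^5,\qquad\tau\in\T .
\]
A nonzero $\xi\in\Z^5$ orthogonal to $(1,K,\dots,K^4)$ has $|\xi|\ge K$. By Fourier series, the mean of a function over $Z$ differs from its mean over $\T^5$ by at most $C/K$ times its $C^7$ norm. So, for a moderate function $F(t,z)$,
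\[
\bar F(t):=\frac{\int_\T(Fp)(t,Z(\tau))\,d\tau}{\int_\T p(t,Z(\tau))\,d\tau}=\int Fp\,dz+O(1/K).
\]
The function $F^\sharp(t,\tau)=\int_0^\tau\big((F-\bar F)p\big)(t,Z(\tau_1))\,d\tau_1$ is periodic in $\tau$.

After $K$, choose a large $\lambda$. Solve $\dot\tau=\lambda/p(t,Z(\tau))$ with $\tau(0)=0$, and put $z(t)=Z(\tau(t))$. Differentiating this equation shows that the path is moderate. Moreover,
\begin{equation}\label{chatter}
\frac d{dt}\Big[\lambda^{-1}F^\sharp(t,\tau(t))\Big]=F(t,z(t))-\bar F(t)+O(1/\lambda).
\end{equation}

We use this for $F=k\mathcal P_z(x)$, with its $x$-derivatives, and for $g(t,z)=\Pi(\vartheta):\nabla v(t,c)$. Define, at $\tau=\tau(t)$,
\[
\tilde v=v-\lambda^{-1}\PP\dv(k\mathcal P)^\sharp,\qquad\tilde k=k\exp(-\lambda^{-1}g^\sharp).
\]
Then $\tilde v=v+O(1/\lambda)$ in $C^2_x$, and $\tilde k/k=1+O(1/\lambda)$. By (\ref{conv}) and (\ref{chatter}),
\[
\|\E(\tilde v,\tilde k\mathcal P_{z(t)})-\E(v,R)\|=O(r)+O(1/K)+O(1/\lambda).
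\]
By (\ref{mean}), $\dv v=0$ and the second condition in (\ref{budget}), we have $\bar g=-\dot k/k+O(1/K)$. Hence (\ref{chatter}) gives
\[
\frac d{dt}\log\tilde k=-g(t,z(t))+O(1/K)+O(1/\lambda).
\]
The number $\delta$ of Lemma \ref{jet}, computed for $\tilde v$, $\tilde k$ and $z(t)$, is therefore $O(r)+O(1/K)+O(1/\lambda)$.

Fix $r$, $K$ and $\lambda$ in this order, and apply Lemma \ref{jet}. Since $1/k$ is moderate, the errors in $\|u-v\|$ can be made smaller than $(2-\sqrt2)\sqrt k$.\qed

\section{A variational resolution in dimension three}

\begin{theorem}\label{dense}
There is an absolute constant $\alpha_0\in(0,\frac12]$ such that, for $0\le\alpha\le\alpha_0$, $\nu\ge0$ and $T>0$, the set
\[
\big\{\,(u(0),\ \dot u+\Lambda u+\nu Au)\ :\ u\text{ is a flow on }[0,T]\,\big\}
\]
is dense in $\mathcal X=H\times L^2(0,T;V^*)$.
\end{theorem}

In view of (\ref{square}), this has the following consequence.

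\begin{corollary}\label{inf}
Let $\nu>0$ and $0\le\alpha\le\alpha_0$. For every $(u_0,f)\in\mathcal X$, the infimum of the self-dual functional (\ref{I}) over smooth flows is zero.
\end{corollary}

It suffices to approximate data $(u_0,f)$ which are $H$-valued trigonometric polynomials in $x$, with $f$ smooth on $[0,T+1]$. We write $C_*$ for constants which may depend on these data, on $T$ and on $\nu$. The theorem will follow from Theorem \ref{remove} and the next lemma.

\begin{lemma}\label{macro}
Let $0\le\alpha\le\frac12$ and $\nu\ge0$. There are $\bar v$, $R$ and $k$ which satisfy the hypotheses of Theorem \ref{remove}, with absolute exponents, and such that
\[
\E(\bar v,R)+\nu A\bar v=f,\qquad\|\bar v(0)-u_0\|^2+k(0)\le C_*\theta^{1/2},\qquad\int_0^Tk\,dt\le C_*\theta^{1/3}.
\]
\end{lemma}

\noindent{\bf Proof:} Let $\sigma\in(0,\frac14]$ be an absolute constant, fixed in Step 4. The constants $C,C_1,C_2$ below do not depend on it. Let $N=2^n$ lie between $\theta^{-4/\sigma}$ and $2\theta^{-4/\sigma}$.

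Let $\Delta_{\le j}$ be a smooth radial Fourier cutoff, equal to $1$ for $|\xi|\le2^j$ and to $0$ for $|\xi|\ge2^{j+1}$. Put $\Delta_j=\Delta_{\le j}-\Delta_{\le j-1}$ for $j\ge0$, and write $v_j=\Delta_jv$ and $v_\le=\Delta_{\le n}v$. For a field $g$ of mean zero, define the symmetric matrix field
\[
\dv^{-1}g=\nabla h+(\nabla h)^T-(\dv h)\,\mathrm{Id},\qquad h=\Delta^{-1}g .
\]
Its divergence is $g$, and $\|\dv^{-1}\Delta_jg\|_{L^1}\le C2^{-j}\|g\|_{L^1}$.

\emph{Step 1: an eddy viscosity.} Let $F(y)=(N^{-2}+|y|^2)^{1/2}y$, a monotone map of $\R^3$, and put
\[
G(v)=\theta\sum_{j=0}^{n+1}2^{(1+\sigma)j}\Delta_jF(v_j)-N^{-3/2}\Delta v .
\]
On the fields of $H$ with spectrum in $|\xi|\le4N$, solve the ordinary differential equation
\begin{equation}\label{ode}
\dot v+\PP\big[\Delta_{\le n}\dv(v_\le\otimes v_\le)+G(v)\big]+\nu Av=f,\qquad v(0)=u_0 .
\end{equation}
Its energy identity is
\begin{equation}\label{en}
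\tfrac12\tfrac d{dt}\|v\|^2+D+\nu\|v\|_\alpha^2=\langle f,v\rangle,
\end{equation}
where
\[
D:=\langle G(v),v\rangle\ge\theta\sum_{j=0}^{n+1}2^{(1+\sigma)j}\|v_j\|_{L^3}^3+N^{-3/2}\|\nabla v\|^2 .
\]
So the solution exists on $[0,T+1]$, with $\|v\|\le C_*$ and $\int D\,dt\le C_*$. Bernstein's inequality and repeated differentiation of (\ref{ode}) show that $v$ is moderate, with exponents depending only on $\sigma$.

\emph{Step 2: a Lyapunov inequality.} Let $M=\theta\|v\|_{\sigma/2}^2$. We claim that
\begin{equation}\label{lyap}
\dot M\le C_1\sigma D+C_*\theta .
\end{equation}
The factor $\sigma$ is the essential point. With $\delta_zw=w(\cdot+z)-w$, we have
\[
\langle(-\Delta)^{\sigma/2}w,g\rangle=c_\sigma\int_{\R^3}\frac{\langle\delta_zw,\delta_zg\rangle}{|z|^{3+\sigma}}\,dz,\qquad0<c_\sigma\le C\sigma .
\]
The bound on $c_\sigma$ holds because $\int_{\R^3}(1-\cos z_1)|z|^{-3-\sigma}dz\ge1/(C\sigma)$. Taking $w=v_j$ and $g=F(v_j)$, and using monotonicity, we get $\langle(-\Delta)^{\sigma/2}v,G(v)\rangle\ge0$.

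For a smooth divergence-free $w$, we have the K\'arm\'an--Howarth--Monin identity (see \cite{DR})
\[
\langle\delta_zw,\delta_z(w\cdot\nabla w)\rangle=\tfrac12\dv_z\int|\delta_zw|^2\delta_zw\,dx .
\]
Indeed $\delta_z(w\cdot\nabla w)=(\delta_zw\cdot\nabla_z)\delta_zw+(w\cdot\nabla_x)\delta_zw$, and the second term is orthogonal to $\delta_zw$. Integrating by parts in $z$, we obtain
\[
\big|\langle(-\Delta)^{\sigma/2}w,w\cdot\nabla w\rangle\big|\le C\sigma\int_{\R^3}\frac{\|\delta_zw\|_{L^3}^3}{|z|^{4+\sigma}}\,dz\le C\sigma\sum_j2^{(1+\sigma)j}\|\Delta_jw\|_{L^3}^3 .
\]
The last step uses $\|\delta_zw\|_{L^3}\le C\sum_j\min(1,2^j|z|)\|\Delta_jw\|_{L^3}$ and Young's inequality for sums. For $w=v_\le$, the right side is at most $C\sigma D/\theta$. Testing (\ref{ode}) with $2\theta(-\Delta)^{\sigma/2}v$ now gives (\ref{lyap}). In particular $M\le C_*$.

Splitting the spectrum at $|\xi|=2N$, we also have
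\[
M\le C\theta\sum_{j=0}^{n+1}2^{\sigma j}\|v_j\|_{L^3}^2+C\theta N^{\sigma-2}\|\nabla v\|^2\le C\theta^{1/3}D^{2/3}+C\theta D .
\]
Hence
\begin{equation}\label{intM}
\int_0^{T+1}M\,dt\le C_*\theta^{1/3}.
\end{equation}

\emph{Step 3: the stress.} Equation (\ref{ode}) reads $\E(v,R_1+R_2)+\nu Av=f$, with
\[
R_1=\Delta_{\le n}(v_\le\otimes v_\le)-v\otimes v,\qquad R_2=\dv^{-1}G(v).
\]
Since $\|\delta_zv\|\le C|z|^{\sigma/2}\|v\|_{\sigma/2}$, we have
\[
\|R_1\|_{L^1}\le CN^{-\sigma/2}\|v\|\,\|v\|_{\sigma/2}\le C_*\theta^{3/2}.
\]
Also
\[
\|R_2\|_{L^1}\le C\theta\sum_{j=0}^{n+1}2^{\sigma j}\big(\|v_j\|^2+N^{-1}\|v_j\|_{L^1}\big)+CN^{-3/2}\|\nabla v\| .
\]
For small $\theta$ these give
\begin{equation}\label{R12}
\|R_1+R_2\|_{L^1}\le C_2M+\theta .
\end{equation}

\emph{Step 4: the reserve.} Fix $\sigma$ so that $C_1C_2\sigma\le c_0$, and set
\[
k=\frac{C_2}{c_0}M+\theta^{1/2}(T+2-t).
\]
Then $k$ and $1/k$ are moderate, and $k$ satisfies the stated bounds by (\ref{intM}). By (\ref{lyap}), the eddy viscosity supplies more energy than the reserve requires:
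\[
\Sigma:=D-\dot k\ge\theta^{1/2}-C_*\theta\ge\theta .
\]

\emph{Step 5: storing the surplus.} Let $L\ge10N$ be a further large parameter. Fix a nonzero even function $\varphi\in C_c^\infty(\{\frac12<|\xi|<2\})$ on $\R^2$. Let $W$ be the multiple of
\[
e_3\sum_{\xi\in\Z^2}\varphi(\xi/L)\,e^{i(\xi_1x_1+\xi_2x_2)}
\]
with $\|W\|=1$. Then $W\in H$ and $\dv(W\otimes W)=0$. By Poisson summation, and since $\alpha\le\frac12$,
\[
\|W\|_{L^1}\le CL^{-1},\qquad\|\dv^{-1}W\|_{L^1}\le CL^{-2},\qquad\|\dv^{-1}AW\|_{L^1}\le CL^{-1}.
\]
Also $\|W\|_\alpha^2\le2L$. Define $a(t)>0$ by
\[
\tfrac12\tfrac d{dt}a^2+\nu\|W\|_\alpha^2\,a^2=\Sigma,\qquad a(0)^2=\theta .
\]
Since $\Sigma\ge\theta$ and $\int\Sigma\,dt\le C_*$, we have $\theta/(1+2\nu L)\le a^2\le C_*$. The equation then gives $\dot a=O(L)$. Put
\[
w=aW,\qquad\bar v=v+w,
\]
\[
R=R_1+R_2-v\otimes w-w\otimes v-\dv^{-1}(\dot w+\nu Aw).
\]
Then $\E(\bar v,R)+\nu A\bar v=f$ and $\|\bar v(0)-u_0\|^2=\theta$. The new terms in $R$ have $L^1$ norm $O(1/L)$, and we fix $L$ so that this is at most $\theta$. All families are now moderate with absolute exponents. By (\ref{R12}),
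\[
\|R\|_{L^1}\le C_2M+2\theta\le c_0k .
\]
Finally, the spectrum of $w$ is disjoint from those of $v$ and $f$. Testing the equation for $\bar v$ with $\bar v$, and using (\ref{en}), gives
\[
\int R:\nabla\bar v\,dx=\tfrac12\tfrac d{dt}\|\bar v\|^2+\nu\|\bar v\|_\alpha^2-\langle f,\bar v\rangle=-D+\Sigma=-\dot k .
\]
This completes the verification of (\ref{budget}).\qed

\noindent{\bf Proof of Theorem \ref{dense}:} Apply Theorem \ref{remove}, with $\beta=1$, to the families of Lemma \ref{macro}. We obtain a flow $u$ with
\[
\|u-\bar v\|\le2\sqrt k,\qquad\|\nabla(u-\bar v)\|\le\theta^{-C_3}.
\]
Here $C_3\ge1$ is absolute; in particular it does not depend on $\alpha\in[0,\frac12]$. The first bound shows that $u(0)\to u_0$ in $H$ as $\theta\to0$. Next,
\[
\dot u+\Lambda u+\nu Au-f=\big(\E(u)-\E(\bar v,R)\big)+\nu A(u-\bar v).
\]
The first term has norm at most $\theta$ in $H$, hence in $V^*$. For the second, interpolation and H\"older's inequality give
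\begin{align*}
\int_0^T\|A(u-\bar v)\|_{V^*}^2\,dt=\int_0^T\|u-\bar v\|_\alpha^2\,dt&\le4\,\theta^{-2C_3\alpha}\int_0^Tk^{1-\alpha}dt\\
&\le C_*\,\theta^{(1-\alpha)/3-2C_3\alpha}.
\end{align*}
This tends to zero when $\alpha\le\alpha_0:=1/(6C_3+2)$.\qed

\section{Generic well-posedness and applications}

In this section, either $\nu=\alpha=0$, or $\nu>0$ and $0<\alpha\le\alpha_0$. To include inviscid limits, we allow an additional classical viscosity $\eps\ge0$. Put
\[
|||u|||^2=\sup_{0\le t\le T}\|u(t)\|^2+\int_0^T\|u\|_\alpha^2\,dt .
\]

\begin{definition}\rm
An \emph{$\eps$-admissible solution} with data $(u_0,f)\in\mathcal X$ is a weakly continuous path $u:[0,T]\to H$, with $u\in L^2(0,T;V)$ and $\eps\nabla u\in L^2(0,T;L^2)$, which satisfies
\[
\dot u+\Lambda u+\nu Au-\eps\Delta u=f,\qquad u(0)=u_0
\]
in the sense of distributions and, for every $t$,
\begin{equation}\label{ineq}
\tfrac12\|u(t)\|^2+\int_0^t\big(\nu\|u\|_\alpha^2+\eps\|\nabla u\|^2\big)\le\tfrac12\|u_0\|^2+\int_0^t\langle f,u\rangle .
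\end{equation}
When $\eps=0$, we simply call $u$ \emph{admissible}.
\end{definition}

\begin{theorem}\label{generic}
There is a dense $G_\delta$ set $\mathcal G\subset\mathcal X$ such that the following hold for every $(u_0,f)\in\mathcal G$.
\begin{enumerate}
\item Problem (\ref{NS}) has exactly one admissible solution $u$.
\item This solution belongs to $C([0,T];H)$, and it satisfies (\ref{ineq}), with $\eps=0$, as an equality.
\item Let $u^j$ be $\eps_j$-admissible solutions, where $\eps_j\to0$ and the data converge to $(u_0,f)$ in $\mathcal X$. Then
\[
|||u^j-u|||\to0,\qquad\eps_j\int_0^T\|\nabla u^j\|^2dt\to0 .
\]
\end{enumerate}
\end{theorem}

\noindent{\bf Proof:} For a flow $U$, let $F=\dot U+\Lambda U+\nu AU$ and $\mathsf d(U)=(U(0),F)$. Let $u$ be $\eps$-admissible with data $\mathsf d=(u_0,f)$. Use $U$ as a test function, and combine the result with (\ref{ineq}) and the energy equality for $U$. This is the usual relative energy computation (see \cite{W}). For $w=u-U$ it gives
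\begin{align*}
&\tfrac12\|w(t)\|^2+\int_0^t\Big(\nu\|w\|_\alpha^2+\tfrac\eps2\|\nabla u\|^2\Big)\\
&\qquad\le\tfrac12\|w(0)\|^2+\int_0^t\Big(\|\nabla U\|_{L^\infty}\|w\|^2+\langle f-F,w\rangle+\tfrac\eps2\|\nabla U\|^2\Big).
\end{align*}
By Young's and Gronwall's inequalities, there is $K_U\ge1$, independent of $u$, $\mathsf d$ and $\eps$, such that
\begin{equation}\label{stab}
|||u-U|||+\Big(\eps\int_0^T\|\nabla u\|^2\Big)^{1/2}\le K_U\big(\|\mathsf d-\mathsf d(U)\|_{\mathcal X}+\sqrt\eps\big).
\end{equation}
The sets
\[
\mathcal G_n=\bigcup_U\big\{\mathsf d\in\mathcal X:\ K_U\|\mathsf d-\mathsf d(U)\|_{\mathcal X}<1/n\big\}
\]
are open, and they are dense by Theorem \ref{dense}. So $\mathcal G=\bigcap_n\mathcal G_n$ is a dense $G_\delta$.

Let $\mathsf d\in\mathcal G$, and choose $U_n$ with $K_{U_n}\|\mathsf d-\mathsf d(U_n)\|_{\mathcal X}<1/n$. Then $\mathsf d(U_n)\to\mathsf d$. Each $U_j$ is admissible for its own data, so (\ref{stab}) gives
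\[
\limsup_{j\to\infty}|||U_j-U_n|||\le1/n .
\]
Thus $(U_n)$ converges in $C([0,T];H)\cap L^2(0,T;V)$ to some $u$, and $|||u-U_n|||\le1/n$. The equation and the energy equality pass to the limit. This proves existence and (2).

For a sequence as in (3), inequality (\ref{stab}) with $U=U_n$ shows that
\[
\limsup_{j\to\infty}\Big(|||u^j-u|||+\Big(\eps_j\int_0^T\|\nabla u^j\|^2\Big)^{1/2}\Big)\le\frac2n
\]
for every $n$. This proves (3). Uniqueness follows by taking a constant sequence with $\eps_j=0$.\qed

\subsection*{Example 1: Leray--Hopf solutions with weak dissipation}
Let $\nu>0$ and $0<\alpha\le\alpha_0$. Leray--Hopf solutions of (\ref{NS}) are admissible. So, outside a meagre subset of $\mathcal X$, the Leray--Hopf solution is unique and satisfies the energy equality. For such data the self-dual principle also selects it. Indeed, by (\ref{square}), Corollary \ref{inf} and Theorem \ref{generic}(3), every minimizing sequence of smooth flows for $I$ converges to this solution in $C([0,T];H)\cap L^2(0,T;V)$.

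\subsection*{Example 2: The three-dimensional Euler equations}
Let $\nu=\alpha=0$. For generic $(u_0,f)\in H\times L^2(0,T;H)$, the Euler equations have exactly one admissible weak solution, and its energy changes only by the work of $f$. The same holds on $[0,\infty)$ for generic data in $H\times L^2_{\rm loc}([0,\infty);H)$. To see this, note that restriction to $[0,T]$ is continuous and open, and intersect the preimages of the sets $\mathcal G$ over integer $T$.

\subsection*{Example 3: The inviscid limit for the classical Navier--Stokes equations}
For the generic data of Example 2, let $u^\eps$ be any Leray--Hopf solutions of
\[
\left\{\begin{array}{rcl}
\partial_tu+(u\cdot\nabla)u+\nabla p&=&\eps\Delta u+f\\
\dv u&=&0\\
u(0)&=&u_0 .
\end{array}\right.
\]
By Theorem \ref{generic}(3), the whole family converges to the Euler solution in $L^2$, uniformly on $[0,T]$, and $\eps\int_0^T\|\nabla u^\eps\|^2dt\to0$. Anomalous dissipation with fixed data can therefore occur only on a meagre subset of $H\times L^2(0,T;H)$.

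\begin{remark}\rm
Three limitations should be noted. First, the constant $\alpha_0$ is small and we have not computed it. The layers of the jet have thickness a high power of $\theta$, and their viscous cost is negligible only for small $\alpha$. Whether $\inf I=0$ for all data when $\alpha=1$ is left open. Second, we do not claim that the infimum is attained. Third, genericity refers to the pair $(u_0,f)$, and nothing is asserted for a force fixed in advance, such as $f=0$.
\end{remark}

\end{document}
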